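\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[2]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathcal R}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\begin{document}

\title[A Higman Embedding Theorem]{A Higman Embedding Theorem for $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $C^*$-algebra is recursively presented if and only if it embeds effectively in a finitely presented $C^*$-algebra. Moreover, there is a torsion-free hyperbolic group with property~(T) whose full $C^*$-algebra contains the stabilization of every recursively presented $C^*$-algebra as an ideal.
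\end{abstract}

\maketitle

\section{Introduction}

Higman's embedding theorem says that a finitely generated group embeds in a finitely presented group exactly when it has a recursively enumerable set of defining relations \cite{hig}. It has analogues for semigroups \cite{mur} and for associative algebras \cite{bel}. Recursive presentations of $C^*$-algebras were introduced by Fox \cite{fox}, who carried over several results from combinatorial group theory and showed that these are the presentations for which the norm can be approximated effectively from above. Whether Higman's theorem holds for $C^*$-algebras has, as far as we know, remained open. The algebraic theorems do not decide the question: the relations are now norm inequalities, and an inclusion of $*$-algebras need not stay injective on passing to enveloping $C^*$-algebras.

Two large classes of $C^*$-algebras are known to embed in finitely presented ones. The first consists of the full $C^*$-algebras of recursively presented groups, to which Higman's theorem applies directly. The second consists of the separable exact $C^*$-algebras, which embed in the Cuntz algebra $\mathcal O_2$ by Kirchberg's theorem \cite{kp}. The second class is uncountable, so a correct analogue of Higman's theorem must ask that the embedding be effective, a condition which is automatic for finitely generated groups. In a related direction, Mehta, Slofstra and Zhao have encoded Turing machines in finitely presented $*$-algebras in order to show that positivity is undecidable \cite{msz}.

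Here we prove Higman's theorem for all $C^*$-algebras, and in a strong form. A single finitely presented algebra receives all the recursively presented ones, and it can be taken to be the full $C^*$-algebra of a torsion-free hyperbolic group $\Gamma$ with property~(T). The embeddings are onto hereditary subalgebras: for every recursively presented $A$, the stabilization $\K\otimes A$ is an ideal in $C^*(\Gamma)$ (Theorem~\ref{thm-main}). Thus the whole representation theory of $A$, topology included, appears in an open subset of the unitary dual of $\Gamma$.

The first step, taken in \S\ref{sec-algebra}, produces a finitely presented algebra. We arrange the generators of $A$ along the diagonal of one operator on $\ell^2\otimes A$ and impose infinitely many relations at once by compressing this operator with computable isometries. Finitely many equations will not determine these isometries in every representation, but they do determine them on an ideal, and this is enough (Proposition~\ref{prop-algebra}).

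The second step, in \S\ref{sec-group}, realizes an enlargement of this algebra as a direct summand in the $C^*$-algebra of a finitely presented Kazhdan group $G$ containing Thompson's group $V$. Disjoint clopen subsets of the Cantor set give commuting Kazhdan subgroups of $G$, and we cut out the summand using the projections onto their fixed vectors (Proposition~\ref{prop-summand}). The Rips construction of Ollivier and Wise \cite{ow} then makes the group hyperbolic. Several older ideas enter here. The rule for multiplying the projections is a form of de~Finetti's theorem, as used in Olshanski's theory of infinite-dimensional groups \cite{ols}. The spectral gap which isolates the summand is a fragment of Schoenberg's description of positive definite functions on spheres \cite{sch}, and we obtain it from Hoeffding's decomposition \cite{hoe}. To prove property~(T) we combine a theorem of Ershov and Jaikin-Zapirain \cite{ej} with a zero--one law like the one used by Dudko and Medynets for characters of $V$ \cite{dm}. Other Thompson-like Kazhdan groups have recently been found by Fournier-Facio, Sauer and Schesler \cite{fss}. Three technical proofs are postponed to appendices.

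In \S\ref{sec-examples} we apply the theorem to particular algebras. We find that the dual of $\Gamma$ has infinite-dimensional isolated points, that every separable $C^*$-algebra embeds in a sequence algebra over $C^*(\Gamma)$, and that the norm of $C^*(\Gamma)$ is not computable. Remark~\ref{rem-limits} records some ways in which the theorem cannot be improved.

\section{The Finitely Presented Algebra}\label{sec-algebra}

We write $\N=\{0,1,\dots\}$, and $\K$ for the compact operators on $\ell^2=\ell^2(\N)$, with matrix units $e_{mn}$. A \emph{polynomial} is a noncommutative $*$-polynomial with rational coefficients, and a \emph{Gaussian polynomial} is one with coefficients in $\Q(i)$.

A $C^*$-algebra $A$ is \emph{recursively presented on} a generating sequence $(y_j)_{j\in\N}$ if it is universal for a recursively enumerable set of relations $\|f(y)\|\le t$ which includes a bound for each $y_j$. Here $f$ is a Gaussian polynomial without constant term and $t\ge0$ is rational. These are the c.e.\ presentations of \cite[\S3]{fox}. A unital $C^*$-algebra is \emph{finitely presented} if it is universal for finitely many partial isometries subject to finitely many polynomial equations. A sequence $(b_j)$ in such an algebra is \emph{computable} if some algorithm, given $j$ and $k$, returns a Gaussian polynomial in the generators which is within $2^{-k}$ of $b_j$.

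It will be enough to embed one algebra. List effectively all recursively enumerable sets of relations, add the relations $\|y_j\|\le1$ to each, and let $A_n$ be the algebra presented by the $n$th set, with generators $y_{n,j}$. After a computable rescaling of its generators, every recursively presented algebra is one of the $A_n$. Let $A_\infty$ be the result of adjoining a unit to the $c_0$-direct sum $\bigoplus_nA_n$. Each $A_n$ is an ideal in $A_\infty$. As a unital algebra, $A_\infty$ is universal for the relations of all the $A_n$ together with
\[
y_{m,j}y_{n,k}=y_{m,j}^*y_{n,k}=y_{m,j}y_{n,k}^*=0\qquad(m\ne n),
\]
and this set of relations is recursively enumerable. We begin by putting it into a form in which only finitely many polynomials occur.

\begin{lemma}\label{lem-normal}
There are polynomials $f_1,\dots,f_p$ in $q$ variables and computable functions $j_{l,t}:\N\to\N$ with the following property. Let $D$ be the universal unital $C^*$-algebra generated by unitaries $a_0,a_1,\dots$ satisfying
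\begin{equation}\label{eq-D}
f_l\bigl(a_{j_{l,1}(n)},\dots,a_{j_{l,q}(n)}\bigr)=0\qquad(1\le l\le p,\ n\in\N).
\end{equation}
Then $A_\infty$ is a direct summand of $D$, and its generators are Gaussian polynomials in the $a_k$ which can be found effectively.
\end{lemma}

\begin{proof}
Adjoin to the presentation of $A_\infty$ a central unitary $\iota$ with $\iota^2=-1$, and replace $i$ by $\iota$ in every relation. In the resulting algebra $D$, the central projection $(1-i\iota)/2$ cuts out $A_\infty$. We now change the presentation three times without changing $D$. All new generators are required to commute with $\iota$.

First, every contraction $y$ can be written uniquely as
\begin{equation}\label{eq-parts}
y=(2b'-1)+\iota(2b''-1)
\end{equation}
with $b'$ and $b''$ positive contractions, and these are polynomials in $y$ and $\iota$. For $t>0$, the relation $\|f\|\le t$ says that $f^*f=t^2b$ for a positive contraction $b$, which is then unique. So we may assume that the generators other than $\iota$ are positive contractions and that the relations are polynomial equations.

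Second, after multiplication by a nonzero rational, each of these polynomials can be built from $0$, $1$ and the generators by forming products, negatives and averages of two terms. Every intermediate expression is automatically a contraction, so we can name it by two new generators as in \eqref{eq-parts}. The equations can then be replaced by equations of the forms
\[
y=0,\quad y=1,\quad y=\iota,\quad y=b,\quad y=-y',\quad y=y'y'',\quad 2y=y'+y'',
\]
in which $y$, $y'$ and $y''$ abbreviate expressions \eqref{eq-parts}.

Third, put $\re u=(u+u^*)/2$ and $\im u=\iota^*(u-u^*)/2$. Replace each positive contraction $b$ by unitaries $u_\alpha$, indexed by the finite binary words, which satisfy
\[
\re u_\alpha=(\re u_{\alpha0})^2\quad\text{and}\quad \im u_\alpha=(\re u_{\alpha1})^2,
\]
and substitute $\re u_\emptyset$ for $b$. These equations make every $\re u_\alpha$ and $\im u_\alpha$ positive. Hence $\im u_\alpha=(1-(\re u_\alpha)^2)^{1/2}$, and $\re u_{\alpha0}$ and $\re u_{\alpha1}$ are the positive square roots of $\re u_\alpha$ and $\im u_\alpha$. So for each positive contraction $b$ there is exactly one solution with $\re u_\emptyset=b$, and it lies in $C^*(b,\iota)$.

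Now all the generators are unitary, and every relation is an instance of one of finitely many polynomial equations. For each equation which occurs, the tuples of indices at which it is imposed form a nonempty recursively enumerable set, and such a set is the range of a computable function.
\end{proof}

Let $\M=M(\K\otimes D)$, the algebra of adjointable operators on the Hilbert module $\ell^2\otimes D$. We identify a partial injection $T$ of $\N$ with the partial isometry in $\M$ which moves the basis vectors accordingly, and a subset of $\N$ with the corresponding projection. We call $T$ \emph{computable} if it is a computable function with decidable domain and range. Put
\[
S(n)=n+1,\qquad s_0(n)=2n,\qquad s_1(n)=2n+1,
\]
and let $e=1-SS^*$ and $x_n=S^ne$.

Suppose that $\Theta$ is a finite set of partial isometries in $\M$ containing $S$, and that $\E$ is a finite set of polynomial equations which are satisfied by $\Theta$ and include $S^*S=1$. A \emph{model} for $\E$ is a family of partial isometries in a unital $C^*$-algebra, indexed by $\Theta$, which satisfies $\E$. We denote the members of a model by the same letters as the members of $\Theta$, and define $e$ and $x_n$ by the same formulas. In every model $e$ is a projection and $x_m^*x_n=\delta_{m,n}e$.

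The next lemma contains all the computability theory which we need. Its proof is in Appendix~\ref{app-computable}.

\begin{lemma}\label{lem-computable}
Every finite set of computable partial injections is contained in a finite set $\Theta$ of partial injections for which there is a finite set $\E$ as above such that, in every model for $\E$,
\begin{equation}\label{eq-pinned}
Tx_n=x_{T(n)}\quad\text{and}\quad T^*x_n=x_{T^{-1}(n)}\qquad(T\in\Theta,\ n\in\N).
\end{equation}
Here a term with an undefined subscript is $0$.
\end{lemma}

We identify $\N\times\N$ with $\N$ by means of $\pair kn=s_1^ns_0(k)=2^n(2k+1)-1$, so that $s_1\pair kn=\pair k{n+1}$. Define
\[
R\pair kn=\pair{k+1}n,\qquad \Delta=\{\pair kk:k\in\N\},\qquad J_{l,t}(n)=\pair{j_{l,t}(n)}n,
\]
and let $d\in\M$ be the diagonal unitary whose entry at $\pair kn$ is $a_k$. Fix a finite set $\Theta_0$ of computable partial injections, and apply Lemma~\ref{lem-computable} to the set consisting of $\Theta_0$, $s_0$, $s_1$, $R$, $\Delta$ and the $J_{l,t}$. Then add $d$ to $\Theta$, and add to $\E$ the equations
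\begin{gather}
Rs_1=s_1R,\qquad Rs_1^*=s_1^*R,\qquad s_1^*s_1=1,\qquad \Delta=e+s_1R\Delta R^*s_1^*,\label{eq-Delta}\\
d^*d=dd^*=1,\qquad ds_1=s_1d,\qquad d\Delta=\Delta d,\label{eq-d}\\
f_l\bigl(J_{l,1}^*dJ_{l,1},\dots,J_{l,q}^*dJ_{l,q}\bigr)=0\qquad(1\le l\le p).\label{eq-f}
\end{gather}
These hold in $\M$; indeed, the left-hand side of \eqref{eq-f} is diagonal, with entries given by \eqref{eq-D}.

Consider a model for $\E$ in a unital $C^*$-algebra $B$, and put $q_k=s_1^k(1-s_1s_1^*)s_1^{*k}$. Since $s_1^*e=0$, the equations \eqref{eq-Delta} give $\Delta q_0=e$ and $\Delta q_{k+1}=s_1R\,\Delta q_k\,R^*s_1^*$. By induction and \eqref{eq-pinned},
\[
\Delta q_k=x_{\pair kk}x_{\pair kk}^*.
\]
By \eqref{eq-d}, the unitary $d$ commutes with $s_1$, $s_1^*$ and $\Delta$, and hence with this projection. So there is a unitary $a_k'\in eBe$ such that $dx_{\pair kk}=x_{\pair kk}a_k'$. Multiplying on the left by powers of $s_1$ and $s_1^*$, we find that
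\begin{equation}\label{eq-diagonal}
dx_{\pair kn}=x_{\pair kn}a_k'\quad\text{and}\quad d^*x_{\pair kn}=x_{\pair kn}a_k'^*\qquad(k,n\in\N).
\end{equation}
In particular $J_{l,t}^*dJ_{l,t}x_n=x_na'_{j_{l,t}(n)}$, and similarly for the adjoint. Applying \eqref{eq-f} to $x_n$ now shows that the $a_k'$ satisfy \eqref{eq-D}. Thus there is a unital homomorphism $\phi:D\to eBe$ with $\phi(a_k)=a_k'$, and $\psi(e_{mn}\otimes a)=x_m\phi(a)x_n^*$ defines a homomorphism of $\K\otimes D$ into $B$. We record the outcome.

\begin{prop}\label{prop-algebra}
Let $\Theta_0$, $\Theta$ and $\E$ be as above. Every model for $\E$ in a unital $C^*$-algebra $B$ determines a homomorphism $\psi:\K\otimes D\to B$ such that
\begin{equation}\label{eq-psi}
\psi(e_{mn}\otimes1)=x_mx_n^*\quad\text{and}\quad\psi(e_{00}\otimes a_k)=x_{2k}^*dx_{2k}.
\end{equation}
Let $L$ be the closed span of the elements $\psi(e_{n0}\otimes a)$.
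\begin{enumerate}
\item $L$ is invariant under left multiplication by the members of the model and their adjoints.
\item If $BL\subset L$, then the range of $\psi$ is an ideal in $B$.
\item If some homomorphism $\rho:B\to\M$ carries the model to $\Theta$, then $\psi$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
Item~(1) follows from \eqref{eq-pinned} and \eqref{eq-diagonal}. Item~(2) holds because the range of $\psi$ is the closed span of $LL^*$, and item~(3) holds because $\rho\circ\psi$ is the inclusion of $\K\otimes D$ in $\M$.
\end{proof}

When $B$ is the universal algebra for $\E$, both (2) and (3) apply. So we already have a finitely presented algebra which contains every $\K\otimes A_n$ as an ideal.

\section{The Hyperbolic Group}\label{sec-group}

Let $X=\{0,1\}^\N$, and write $[\mu]$ for the set of sequences which begin with the finite word $\mu$. A homeomorphism $v$ of $X$ \emph{carries $\mu$ to $\nu$} if $v(\mu x)=\nu x$ for all $x\in X$. Thompson's group $V$ consists of the homeomorphisms which are locally of this form. It is simple and finitely presented \cite[\S6]{cfp}. We will often use two elementary facts: any two nonempty clopen sets are related by a bijection which is locally of this form, and such a bijection between proper clopen subsets of $X$ extends to an element of $V$.

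Suppose that $s_0$ and $s_1$ are isometries in a unital $C^*$-algebra with $s_0s_0^*+s_1s_1^*=1$, and put $s_\mu=s_{\mu_1}\cdots s_{\mu_k}$. Then $V$ maps into the unitary group: if the $[\mu_i]$ partition $X$ and $v$ carries $\mu_i$ to $\nu_i$, then $v$ goes to $\sum_is_{\nu_i}s_{\mu_i}^*$ (see \cite{nek}). For a unitary $u$ we write
\[
u_\mu=s_\mu us_\mu^*+1-s_\mu s_\mu^*.
\]
Two symmetries (that is, self-adjoint unitaries) will play a special role:
\begin{equation}\label{eq-zw}
z=-1\quad\text{and}\quad w=2^{-1/2}(s_0s_0^*+s_0s_1^*+s_1s_0^*-s_1s_1^*).
\end{equation}

In $\M$ we use the isometries $s_0$ and $s_1$ of \S\ref{sec-algebra}. As $\gamma$ runs through the words made of blocks $10$ and $11$, the empty word included, the sets $s_{\gamma0}(\N)$ partition $\N$. So for each symmetry $u\in\M$, the sum $\hat u=\sum_\gamma s_{\gamma0}us_{\gamma0}^*$ converges strictly to a symmetry satisfying
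\begin{equation}\label{eq-hat}
\hat u=s_0us_0^*+s_{10}\hat us_{10}^*+s_{11}\hat us_{11}^*.
\end{equation}
Let $\Sigma_0$ be a finite set of symmetries in $\M$ which contains $z$ and $w$, and let $\Sigma=\Sigma_0\cup\{\hat u:u\in\Sigma_0\}$. By a \emph{frame} in a unital $C^*$-algebra we mean a pair of isometries as above together with a family of symmetries indexed by $\Sigma$, in which $z$ and $w$ are given by \eqref{eq-zw}.

Let $F$ be the group generated by $V$ and symbols $u_\mu$, for $u\in\Sigma$ and nonempty words $\mu$, subject to
\begin{align*}
u_\mu^2&=1,\\
vu_\mu v^{-1}&=u_\nu&&\text{if $v\in V$ carries $\mu$ to $\nu$,}\\
u_\mu u'_\nu&=u'_\nu u_\mu&&\text{if $[\mu]\cap[\nu]=\emptyset$.}
\end{align*}
This group is finitely presented. Indeed, it is generated by $V$ and the $u_0$; the second family of relations defines the other $u_\mu$ and says that $u_0$ commutes with the copy of $V$ supported in $[1]$; and every relation in the third family is conjugate to one with $(\mu,\nu)=(0,1)$ or $(0,10)$. For each nonempty word $\alpha$ there is an endomorphism $g\mapsto g_\alpha$ of $F$ which sends $u_\mu$ to $u_{\alpha\mu}$ and sends $v\in V$ to its copy supported in $[\alpha]$. If $v$ carries $\alpha$ to $\beta$, then $vg_\alpha v^{-1}=g_\beta$. Every frame gives a unitary representation of $F$, and the two meanings of the subscripts agree.

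We call $r\in F$ \emph{valid} if it is sent to $1$ by the given frame in $\M$. For a finite set $\R$ of valid elements, let $G=G_\R$ be the quotient of $F$ by the relations $r=r_0=1$ for $r\in\R$. It is finitely presented, and the endomorphisms $g\mapsto g_\alpha$ descend to it. Let $B=B_\R$ be the universal unital $C^*$-algebra generated by a frame which sends $\R$ to $1$. There are canonical homomorphisms
\[
\pi:C^*(G)\to B\quad\text{and}\quad\rho:B\to\M.
\]
Our aim is to show that, when $\R$ is large enough, $\pi$ identifies $B$ with a direct summand of $C^*(G)$. We first check that group relations are as expressive as polynomial ones.

\begin{lemma}\label{lem-relation}
For every polynomial $f$ in the members of a frame, one can effectively find an element of $\Q[F]$ which is sent to $f$ by every frame. There is also $r\in F$ such that a frame satisfies $f=0$ if and only if it sends $r$ to $1$.
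\end{lemma}

\begin{proof}
For the first assertion, note that $s_\mu s_\mu^*=(1-z_\mu)/2$, that $s_\nu s_\mu^*=vs_\mu s_\mu^*$ when $v$ carries $\mu$ to $\nu$, that $s_a=s_{a0}s_0^*+s_{a1}s_1^*$, and that $u=s_0^*u_0s_0$.

Since $z_0z_1$ is sent to $-1$, some positive integer multiple $Nf$ is a sum of an even number $m$ of elements of $F$. Choose $n\ge1$ with $2^n>m$, and add pairs $1,-1$ to write $Nf=\sum_\alpha g^\alpha$, where $\alpha$ runs through the words of length $n$. Put
\[
h=\prod_{|\alpha|=n}(g^\alpha)_{0\alpha},\qquad W_k=\prod_{|\beta|=k}w_{0\beta},\qquad W=W_{n-1}\cdots W_0,
\]
and let $g=W^{-1}hW$ and $\nu=0^{n+1}$. In any frame we have $Ws_\nu=2^{-n/2}\sum_\alpha s_{0\alpha}$, and hence $s_\nu^*gs_\nu=2^{-n}Nf$. So the product of the projections $s_\nu s_\nu^*$ and $gs_\nu s_\nu^*g^{-1}$ has norm $2^{-n}N\|f\|\le2^{-n}m<1$. These projections therefore commute if and only if $f=0$, and we can take $r=(z_\nu gz_\nu g^{-1})^2$.
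\end{proof}

For a clopen set $U\subset X$, let $V(U)$ be the group of elements of $V$ supported in $U$, and let $G(U)$ be the subgroup of $G$ generated by $V(U)$ and the $u_\mu$ with $[\mu]\subsetneq U$. For fixed $u$ these $u_\mu$ are conjugate under $V(U)$, so a single word $\mu$, which may be as long as we like, would do. It follows that $vG(U)v^{-1}=G(vU)$ for $v\in V$. Also $G(X)=G$ and $G([\mu])=\{g_\mu:g\in G\}$, and the groups attached to disjoint sets commute.

Given a unitary representation of $G$ and a clopen set $I$, we write $E_I$ for the projection onto the vectors fixed by $G(X\setminus I)$, and we abbreviate $E_{[\mu]}$ to $E_\mu$. Thus $E_\varnothing$ is the projection onto the $G$-invariant vectors. The next two results are proved in Appendices~\ref{app-finetti} and~\ref{app-T}.

\begin{lemma}\label{lem-finetti}
If $I$ and $J$ are clopen and $I\cup J\ne X$, then $E_IE_J=E_{I\cap J}$. The same is true for the projections defined using the groups $V(X\setminus I)$.
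\end{lemma}

\begin{prop}\label{prop-T}
There is a finite set $\Theta_0$ of computable involutions of $\N$ with the following property. If $\Sigma_0\supset\Theta_0$, then there is a finite set $\R_0$ of valid elements such that $G_\R$ has property~(T) whenever $\R\supset\R_0$.
\end{prop}

We need a few more relations. Call a tuple of words \emph{separated} if the corresponding cylinders are pairwise disjoint and do not cover $X$. Any separated tuple can be carried to any other of the same length by an element of $V$. For a separated pair $(\mu,\nu)$, let $\tau_{\mu,\nu}\in V$ be the transposition of $[\mu]$ and $[\nu]$, and let $w_{\mu,\nu}=vw_0v^{-1}$, where $v$ carries $(00,01)$ to $(\mu,\nu)$; the choice of $v$ is immaterial. Multiplication of $2\times2$ matrices shows that the following identities hold in $\M$:
\begin{gather}
z_\mu=z_{\mu0}z_{\mu1},\qquad w_{\mu,\nu}=w_{\mu0,\nu0}\,w_{\mu1,\nu1},\label{eq-split}\\
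w_{\mu,\nu}\,z_\nu\,w_{\mu,\nu}=\tau_{\mu,\nu},\label{eq-swap}\\
w_{\mu,\nu}\,g_\mu g_\nu=g_\mu g_\nu\,w_{\mu,\nu}\qquad(g\in F).\label{eq-commute}
\end{gather}

Next let $(\mu_1,\dots,\mu_4)$ be separated, and write $w_{ij}$ for $w_{\mu_i,\mu_j}$. In $\M$ the elements $w_{12}w_{34}$ and $w_{13}w_{24}$ commute. Their product $H$ acts on the four blocks as the Fourier transform of $(\mathbb Z/2)^2$, with $\mu_1$ at the origin. Every permutation of $(\mathbb Z/2)^2$ is affine, so conjugation by $H$ turns it into a signed permutation which fixes the first basis vector. Thus, for each of the $24$ elements $v\in V$ which permute the four words and are the identity off their cylinders,
\begin{equation}\label{eq-fourier}
H^2=1,\quad\text{and $HvH$ is a product of elements $\tau_{\mu_i,\mu_j}$ and $z_{\mu_i}$ with $i,j\ge2$.}
\end{equation}

Up to conjugation by $V$, each of \eqref{eq-split}--\eqref{eq-fourier} need only be imposed for one tuple of words, and \eqref{eq-commute} only for generators $g$ of $F$. So there is a finite set $\R_1$ of valid elements such that all these identities hold in $G_\R$ whenever $\R\supset\R_1$. By \eqref{eq-split} we then have $z_\mu\in G([\mu])$ and $w_{\mu,\nu}\in G([\mu]\cup[\nu])$.

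\begin{prop}\label{prop-summand}
Suppose that $\R\supset\R_1$ and that $G=G_\R$ has property~(T). Then there is a computable central projection $Z\in C^*(G)$ such that $\pi$ restricts to an isomorphism of $ZC^*(G)$ onto $B_\R$.
\end{prop}

\begin{proof}
Each $G(U)$ is a quotient of $G$, and so has property~(T). Hence there is a projection in $C^*(G)$ which acts as $E_I$ in every representation \cite{aw}. It is the spectral projection at the isolated point $1$ for the average of a finite symmetric generating set of $G(X\setminus I)$. We call it $E_I$ too, and work in a faithful representation of $C^*(G)$.

For a nonempty word $\mu$, choose $\nu$ such that $(\mu,\nu)$ is separated, and define
\[
c_\mu=E_\mu w_{\mu,\nu}E_\mu.
\]
This self-adjoint contraction does not depend on $\nu$, because any two choices are related by an element of $V(X\setminus[\mu])$. Since $g_\mu$ commutes with $E_\mu$ and $g_\nu E_\mu=E_\mu$, \eqref{eq-commute} shows that $c_\mu$ commutes with $G([\mu])$.

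We first show that $2^{-1/2}$ is not a limit point of the spectrum of $c=c_\mu$. On the range of $E_\varnothing$ we have $c=1$, so consider $\xi\in\ran(E_\mu-E_\varnothing)$. Extend $\mu_1=\mu$ to a separated quadruple, write $E_i$ and $E_{ij}$ for the projections attached to $[\mu_i]$ and $[\mu_i]\cup[\mu_j]$, and put $\eta=H\xi=w_{12}w_{34}w_{13}\xi$. The vector $w_{13}\xi$ lies in the range of $E_{13}$, so Lemma~\ref{lem-finetti} gives $E_{12}w_{13}\xi=E_1w_{13}\xi=c\xi$. Since $w_{12}$ commutes with $E_{12}$ and $E_{12}w_{34}=E_{12}$, we deduce that
\[
E_{12}\eta=w_{12}c\xi\quad\text{and}\quad E_1\eta=c^2\xi.
\]
By \eqref{eq-fourier}, $\eta$ is fixed by all permutations of the four words. Thus $\|E_{ij}\eta\|=\|c\xi\|$ and $\|E_i\eta\|=\|c^2\xi\|$ for all $i\ne j$. By Lemma~\ref{lem-finetti} again, the four operators $E_i$ and the six operators $E_{ij}-E_i-E_j$ are mutually orthogonal projections on the kernel of $E_\varnothing$. Therefore
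\[
\|c\xi\|^2-2\|c^2\xi\|^2\ge0\quad\text{and}\quad4\|c^2\xi\|^2+6\bigl(\|c\xi\|^2-2\|c^2\xi\|^2\bigr)\le\|\xi\|^2.
\]
In other words, $c^2(1-2c^2)\ge0$ and $(1-2c^2)(1-4c^2)\ge0$ on $\ran(E_\mu-E_\varnothing)$. So the spectrum of $c$ lies in $[-\frac12,\frac12]\cup\{\pm2^{-1/2},1\}$.

The spectral projection $P_\mu$ of $c_\mu$ at $2^{-1/2}$ therefore belongs to $C^*(G)$. It satisfies $P_\mu\le E_\mu-E_\varnothing$, it commutes with $G([\mu])$, and $vP_\mu v^{-1}=P_\nu$ when $v$ carries $\mu$ to $\nu$.

Next we compute the action of $\omega=w_{\mu,\nu}$ and $\tau=\tau_{\mu,\nu}$ on a vector $\xi\in\ran P_\mu$. By \eqref{eq-swap} we have $\tau\omega\xi=\omega z_\nu\xi=\omega\xi$. Since $E_\mu\omega\xi=2^{-1/2}\xi$, it follows that $E_\nu\omega\xi=2^{-1/2}\tau\xi$. The projections $E_\mu$ and $E_\nu$ are orthogonal on the kernel of $E_\varnothing$, and these two components account for the whole norm of $\omega\xi$. Using $\omega^2=1$ for the second formula, we obtain
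\begin{equation}\label{eq-linear}
\omega\xi=2^{-1/2}(\xi+\tau\xi)\quad\text{and}\quad\omega\tau\xi=2^{-1/2}(\xi-\tau\xi).
\end{equation}
Hence $z_\mu\xi=\tau\omega\tau\omega\tau\xi=-\xi$. In particular $P_\mu P_{\mu'}=0$ whenever $[\mu]$ and $[\mu']$ are disjoint, because $z_\mu$ acts as $-1$ on the range of the first and as $1$ on the range of the second.

We claim that
\begin{equation}\label{eq-additive}
P_\mu=P_{\mu0}+P_{\mu1}.
\end{equation}
For $a\in\{0,1\}$ and $\xi\in\ran E_{\mu a}$, \eqref{eq-split} gives $\omega\xi=w_{\mu a,\nu a}\xi$, which lies in the range of $E_{[\mu a]\cup[\nu a]}$. So $c_\mu\xi=c_{\mu a}\xi$ by Lemma~\ref{lem-finetti}, and thus
\[
\ran P_{\mu a}=\ran P_\mu\cap\ran E_{\mu a}.
\]
The symmetries $z_{\mu0}$ and $z_{\mu1}$ commute with $P_\mu$, and their product is $-1$ on its range. So this range is the sum of the part fixed by $z_{\mu1}$ and the part fixed by $z_{\mu0}$. Suppose that $\xi\in\ran P_\mu$ is fixed by $z_{\mu1}$. Then $z_{\nu1}$ fixes both $\xi$ and $\tau\xi$, and so it fixes $\omega\xi$ by \eqref{eq-linear}. By \eqref{eq-split} and \eqref{eq-swap}, $\tau_{\mu1,\nu1}=\omega z_{\nu1}\omega$, and this element therefore fixes $\xi$. Consequently $\xi$ lies in the range of $E_{[\mu0]\cup[\nu1]}$ as well as that of $E_\mu$, and Lemma~\ref{lem-finetti} gives $\xi\in\ran E_{\mu0}$. In the same way, the part fixed by $z_{\mu0}$ lies in $\ran E_{\mu1}$. This proves \eqref{eq-additive}.

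Let $Z$ be the sum of the projections attached to the two words of length one. By \eqref{eq-additive}, $Z=\sum_iP_{\mu_i}$ whenever the $[\mu_i]$ partition $X$, so $Z$ commutes with $V$. If $[\nu]$ is disjoint from $[\mu]$, then $u_\mu$ acts trivially on the ranges of $P_{\nu0}$ and $P_{\nu1}$. Hence
\begin{equation}\label{eq-local}
u_\mu(Z-P_\mu)=Z-P_\mu.
\end{equation}
The group $G([0])$ commutes with $P_0$ and acts trivially on the range of $P_1$. Together with $V$ it generates $G$, so $Z$ is central.

We now construct a frame in $ZC^*(G)$. If $v$ carries $\mu$ to $\nu$, then $T_{\nu,\mu}=vP_\mu$ is a partial isometry from $P_\mu$ to $P_\nu$ which does not depend on $v$. We have $T_{\nu,\mu}^*=T_{\mu,\nu}$, $T_{\lambda,\nu}T_{\nu,\mu}=T_{\lambda,\mu}$ and $T_{\nu,\mu}=T_{\nu0,\mu0}+T_{\nu1,\mu1}$. It follows that $\bar s_a=T_{a0,0}+T_{a1,1}$ is an isometry in $ZC^*(G)$ with range projection $P_a$, and that $\bar s_\nu\bar s_\mu^*=T_{\nu,\mu}$. By \eqref{eq-local}, $\bar u=\bar s_\mu^*u_\mu\bar s_\mu$ is a symmetry. It is independent of $\mu$, and
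\[
Zu_\mu=\bar s_\mu\bar u\bar s_\mu^*+Z-P_\mu.
\]
We have seen that $\bar z=-Z$, and \eqref{eq-linear} for the pair $(00,01)$ says that $\bar w$ is given by \eqref{eq-zw}. So we have a frame, and the associated representation of $F$ is $g\mapsto Zg$. This sends $\R$ to the identity, so there is a homomorphism $\theta:B_\R\to ZC^*(G)$ with $\theta(\pi(x))=Zx$ for all $x\in C^*(G)$.

In any representation of $B_\R$, the group $G([1])$ acts trivially on the range of $s_0$, and its element $z_1$ acts as $-1$ on the range of $s_1$. Thus $\pi(E_{[0]})=s_0s_0^*$ and $\pi(c_0)=2^{-1/2}s_0s_0^*$, so that $\pi(P_0)=s_0s_0^*$. Likewise $\pi(P_1)=s_1s_1^*$, and hence $\pi(Z)=1$. Since $\pi$ is surjective by Lemma~\ref{lem-relation}, $\theta$ is an inverse for the restriction of $\pi$.

Finally, the spectral projection of a computable self-adjoint element at an isolated point is computable: it is the value of a piecewise linear function with rational data, and such a function is an effective uniform limit of rational polynomials. Applying this twice shows that the $E_I$, the $P_\mu$ and $Z$ are computable.
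\end{proof}

We can now assemble the pieces.

\begin{thm}\label{thm-main}
There is a torsion-free hyperbolic group $\Gamma$ with property~(T) such that the following are equivalent for every $C^*$-algebra $A$ with a generating sequence $(y_j)$.
\begin{enumerate}
\item $A$ is recursively presented on $(y_j)$.
\item There is an injective homomorphism of $A$ into a finitely presented $C^*$-algebra which carries $(y_j)$ to a computable sequence.
\item There is an isomorphism of $\K\otimes A$ onto an ideal in $C^*(\Gamma)$ which carries $(e_{00}\otimes y_j)$ to a computable sequence.
\end{enumerate}
\end{thm}

\begin{proof}
Take $\Theta_0$ from Proposition~\ref{prop-T}, and then $\Theta$ and $\E$ from Proposition~\ref{prop-algebra}. For $T\in\Theta$, the operator
\[
\sigma(T)=s_0(1-TT^*)s_0^*+s_0Ts_1^*+s_1T^*s_0^*+s_1(1-T^*T)s_1^*
\]
is a symmetry, and $T=s_0^*\sigma(T)s_1$. Let $\Sigma_0$ consist of $z$, $w$, the members of $\Theta_0$ and the $\sigma(T)$. The frame in $\M$ satisfies finitely many polynomial equations which say that
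\begin{enumerate}
\item[(a)] the elements $s_0^*\sigma(T)s_1$ form a model for $\E$;
\item[(b)] $s_0$, $s_1$ and the members of $\Theta_0$ equal their counterparts in this model, and each $\sigma(T)$ is obtained from the model by the formula above; and
\item[(c)] \eqref{eq-hat} holds for every $u\in\Sigma_0$.
\end{enumerate}
Let $\R$ consist of $\R_0$, $\R_1$ and the elements which Lemma~\ref{lem-relation} assigns to these equations, and put $G=G_\R$ and $B=B_\R$. Then (a)--(c) hold in $B$.

By Proposition~\ref{prop-algebra} we have an injective homomorphism $\psi:\K\otimes D\to B$. By~(b), the space $L$ is invariant under $s_0$, $s_1$, their adjoints and $\Sigma_0$. We check by induction on $n$ that $\hat ux_n\in L$ for $u\in\Sigma_0$. If $n=2m$, then $\hat ux_n=\hat us_0x_m=s_0ux_m$. If $n$ is odd, then $n=s_{1a}(m)$ for some $a$ and some $m<n$, and $\hat ux_n=s_{1a}\hat ux_m$. Since $L$ is generated by the $x_n$ as a right $\phi(D)$-module, $\hat uL\subset L$. Thus $BL\subset L$, and the range of $\psi$ is an ideal in $B$.

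The group $G$ is finitely presented and has property~(T), and $B\cong ZC^*(G)$ by Proposition~\ref{prop-summand}. By \cite[Theorem~1.1 and \S2.1]{ow}, every finitely presented group fits into an exact sequence
\[
1\to N\to\Gamma\to G\to1
\]
in which $\Gamma$ is torsion-free and hyperbolic and $N$ has property~(T). Then $\Gamma$ has property~(T), because this property is preserved by extensions \cite[Theorem~1.7.1]{bhv}. The projection $p_N$ onto the $N$-invariant vectors is a computable central element of $C^*(\Gamma)$, and the quotient map restricts to an isomorphism of $p_NC^*(\Gamma)$ onto $C^*(G)$. So $Z$ corresponds to a computable central projection $Z'\in C^*(\Gamma)$, and the canonical map $C^*(\Gamma)\to B$ restricts to an isomorphism on $Z'C^*(\Gamma)$.

Suppose that (1) holds. Then $A$ is one of the $A_n$, and so is an ideal in $D$ by Lemma~\ref{lem-normal}. Hence $\psi(\K\otimes A)$ is an ideal in $B$, and corresponds to an ideal in $C^*(\Gamma)$. By Lemma~\ref{lem-normal}, \eqref{eq-psi} and Lemma~\ref{lem-relation}, we can effectively find $b_j\in\Q(i)[\Gamma]$ whose image in $B$ is $\psi(e_{00}\otimes y_j)$. The sequence $(Z'b_j)$ is computable, and (3) follows.

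Since $C^*(\Gamma)$ is finitely presented, (3) implies (2).

Suppose that (2) holds. In a recursively presented algebra, and in particular in a finitely presented one, the set of true inequalities $\|f\|<t$, for $f$ a Gaussian polynomial in the generators and $t$ rational, is recursively enumerable \cite[\S3]{fox}. Each $f(y)$ can be effectively approximated by such polynomials, so the set of pairs $(f,t)$ with $\|f(y)\|<t$ is also recursively enumerable. The corresponding relations $\|f(y)\|\le t$ present $A$, which gives~(1).
\end{proof}

\begin{cor}\label{cor-corner}
Every recursively presented $C^*$-algebra $A$ is isomorphic to a hereditary subalgebra of $C^*(\Gamma)$. If $A$ is unital, then $A\cong pC^*(\Gamma)p$ for some projection $p\in C^*(\Gamma)$.
\end{cor}

\begin{proof}
The subalgebra $e_{00}\otimes A$ is hereditary in $\K\otimes A$.
\end{proof}

\section{Examples}\label{sec-examples}

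Throughout this section $\Gamma$ is the group of Theorem~\ref{thm-main}. Units and equations can be expressed by norm relations, and so can the condition $0\le y\le1$, which says that $y=y^*$ and $\|2y-1\|\le1$. Thus the usual presentations of the Cuntz algebras, the CAR algebra, the Toeplitz algebra and the full $C^*$-algebras of recursively presented groups are recursive, and all these algebras are corners of $C^*(\Gamma)$. In particular $C^*(\Gamma)$ has both purely infinite simple ideals and simple AF ideals, and it is not finite. Non-finite full group $C^*$-algebras were found by Eckhardt \cite{eck}.

Wang proved that the finite-dimensional irreducible representations of a Kazhdan group are isolated in its dual \cite{wan}. Commutative algebras show that there can be other isolated points, even for a hyperbolic group.

\begin{prop}\label{prop-dual}
The unitary dual $\widehat\Gamma$ has infinitely many infinite-dimensional isolated points. It has open subsets homeomorphic to the Cantor set, to the Hilbert cube and to each finite simplicial complex.
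\end{prop}

\begin{proof}
If $A$ is recursively presented, then the ideal $\K\otimes A$ determines an open subset of $\widehat\Gamma$ which is homeomorphic to $\widehat A$ and consists of infinite-dimensional representations. Apply this to the universal algebra for a sequence of mutually orthogonal projections, and to the universal unital algebras for a sequence of commuting projections and for a sequence of commuting positive contractions. For a finite complex, use commuting positive contractions indexed by the vertices, with sum $1$, whose product over each non-simplex is $0$.
\end{proof}

Algebras which are not recursively presented can still be approximated.

\begin{prop}
Every separable $C^*$-algebra $A$ embeds in
\[
\ell^\infty(\N,C^*(\Gamma))/c_0(\N,C^*(\Gamma)).
\]
\end{prop}

\begin{proof}
Let $(y_j)$ be a generating sequence of contractions, and list the Gaussian polynomials without constant term as $g_1,g_2,\dots$. For each $n$, choose rationals $t_k$ with $\|g_k(y)\|\le t_k\le\|g_k(y)\|+1/n$ for $k\le n$, and let $C_n$ be universal for a sequence of contractions satisfying $\|g_k\|\le t_k$ for $k\le n$. Then $C_n$ is recursively presented and maps onto $A$. So the norm of $g_k$ in $C_n$ tends to $\|g_k(y)\|$ as $n\to\infty$, and it remains to embed each $C_n$ in $C^*(\Gamma)$.
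\end{proof}

Fritz, Netzer and Thom raised the problem of computing the norm in a full group $C^*$-algebra \cite{fnt}. Goldbring and Sinclair have shown, using results from quantum complexity theory, that this is impossible for products of free groups \cite{gs}. For $\Gamma$, whose word problem is solved by Dehn's algorithm, the same conclusion follows directly from the halting problem.

\begin{prop}
No algorithm computes the norms in $C^*(\Gamma)$ of the elements of $\Q(i)[\Gamma]$ to within $1/4$.
\end{prop}

\begin{proof}
Let $C\subset\N$ be recursively enumerable but not decidable, and let $A$ be universal for projections $y_j$ such that $y_j=0$ for $j\in C$. Then $\|y_j\|=1$ for $j\notin C$. By Theorem~\ref{thm-main} we can effectively find an element of $\Q(i)[\Gamma]$ within $1/8$ of the image of $y_j$, so such an algorithm would decide $C$.
\end{proof}

\begin{remark}\label{rem-limits}
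Some restriction on $A$ is needed in Corollary~\ref{cor-corner}, because no separable $C^*$-algebra contains all separable $C^*$-algebras \cite{jp}. Nor can ``ideal'' be replaced by ``direct summand'', even up to Morita equivalence. A direct summand of $C^*(\Gamma)$ which is Morita equivalent to $C([0,1])$ would be unital, and would give an interval of finite-dimensional representations in $\widehat\Gamma$, contrary to Wang's theorem.

Our ideals all lie in the kernel of the regular representation. Indeed, the summand $Z'C^*(\Gamma)$ contains a unital copy of $\mathcal O_2$, whereas $C_r^*(\Gamma)$ has a faithful trace.

It is natural to ask next for an analogue of the Boone--Higman problem: does every $C^*$-algebra with computable norm embed effectively in a \emph{simple} finitely presented $C^*$-algebra? Our equations determine the generators only on an ideal, and we do not know the answer.
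\end{remark}

\appendix

\section{Proof of Lemma~\ref{lem-computable}}\label{app-computable}

Call a partial injection of $\N$ \emph{definable} if it belongs to a finite set $\Theta$ of partial injections for which some finite $\E$ forces \eqref{eq-pinned}. Since we can take unions of such pairs $(\Theta,\E)$, it suffices to show that every computable partial injection is definable.

The shift $S$ is definable. The class of definable maps is closed under composition, inversion and unions of two maps with disjoint domains and ranges, and the definable sets form a Boolean algebra: in each case we add the new operator to $\Theta$ and its defining formula to $\E$. In particular, finite sets are definable.

We will use the following \emph{recursion principle}. Let $T$ be a partial injection, and let $C_1,\dots,C_k$ be definable sets which partition $\N$. Suppose that, for each $l$, either $TC_l$ is definable or
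\[
TC_l=A_lTB_l,
\]
where $A_l$ and $B_l$ are definable and $B_l$ has domain $C_l$. Suppose also that, starting from any $n$, repeated application of the maps $B_l$ leads to a set of the first kind. If we add these $k$ equations to $\E$, then induction on the number of steps shows that $Tx_n=x_{T(n)}$ in every model. If $T=T^*$, we add this equation too, and $T$ is definable. The same conclusion holds if the domain $C$ and the range $C'$ of $T$ are definable: the equations $T^*T=C$ and $T^*=T^*C'$ then force the second half of \eqref{eq-pinned}.

For $p\ge1$, the set $T=p\N$ agrees with $S^pTS^{*p}$ on $\{n\ge p\}$, so it is definable. Multiplication by $p$, which we call $T'$, agrees with $S^pT'S^*$ on $\{n\ge1\}$ and has range $p\N$, so it is definable. Thus every map $n\mapsto pn+b$ is definable, including $s_0$ and $s_1$. The set $T=\{2^n-1:n\in\N\}$ meets the even numbers in $\{0\}$ and agrees with $s_1Ts_1^*$ on the odd numbers. It is the range of the map $Q(n)=2^n-1$, which agrees with $s_1QS^*$ on $\{n\ge1\}$. So $Q$ is definable.

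\begin{lemma}\label{lem-sets}
Every decidable set $C\subset\N$ is definable.
\end{lemma}

\begin{proof}
Regard $n\in\N$ as a configuration of registers, in which register $i$ holds the exponent of the $i$th prime $p_i$ in $n+1$. The map $I_i(n)=p_in+p_i-1$ adds $1$ to register $i$. It is definable, and so is the set $I_i^b(1-I_iI_i^*)I_i^{*b}$ on which that register holds $b$.

Choose a register machine \cite{min} which, started on line $0$ with $n$ in the first register and $0$ in the others, stops on an accepting line if $n\in C$ and on a rejecting line otherwise. Use one further register to hold the line number, and another as a clock. Call a configuration \emph{active} if its clock is positive and its line number is that of a non-halting instruction. A step from an active configuration carries out the instruction and subtracts $1$ from the clock. Because of the clock, every run reaches an inactive configuration.

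The active configurations split into finitely many definable sets $C_l$, according to the line number and the outcome of the zero test. On $C_l$ the step is a definable map $B_l$, namely the restriction of a product of maps $I_i$ and $I_i^*$. Let $T_+$ and $T_-$ be the sets of configurations whose runs end on the accepting and the rejecting line. They satisfy $T_\pm C_l=B_l^*T_\pm B_l$, and their inactive parts are definable. So $T_+$ and $T_-$ are definable.

Let $I$ be the map which adds $1$ to the clock. The set $T_0=\{I^tQ(n):n,t\in\N\}$ of initial configurations is definable, since it agrees with $IT_0I^*$ where the clock is positive and with $QQ^*$ elsewhere. The set $T=\{I^tQ(n):n\in C,\ t\in\N\}$ satisfies
\[
T=T^*=TT_0=I^*TI,\qquad TT_+=T_0T_+,\qquad TT_-=0.
\]
Add these equations to $\E$. In any model, $Tx_m=0$ for $m\notin T_0$. If $m\in T_0$, then $I^t(m)$ lies in $T_+$ or $T_-$ for large $t$, according as $m\in T$ or not. Then $Tx_m=I^{*t}Tx_{I^t(m)}$ equals $x_m$ in the first case and $0$ in the second. So $T$ is definable, and so is $C=Q^*TQ$.
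\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-computable}]
By Lemma~\ref{lem-sets} we may use any decidable sets in the recursion principle. The map $R$ agrees with $s_0Ss_0^*$ on the even numbers and with $s_1Rs_1^*$ on the odd numbers, so it is definable. The flip $\Phi\pair kn=\pair nk$ fixes $\pair00$, agrees with $R\Phi s_1^*$ where $n>0$, and agrees with $s_1\Phi R^*$ where $n=0<k$. So it too is definable.

For a computable function $f:\N\to\N$, consider the self-adjoint partial injection
\[
\Psi_f\pair kn=\pair k{f(k)-n}\qquad(0\le n\le f(k)).
\]
Where $f(k)-2n$ is $0$, $1$ or $-1$, it agrees with $1$, $s_1$ or $s_1^*$ respectively. It agrees with $s_1\Psi_fs_1$ where $f(k)-2n\ge2$, and with $s_1^*\Psi_fs_1^*$ on the rest of its domain. Each step of this recursion lowers $|f(k)-2n|$ by $2$, so $\Psi_f$ is definable. Note that $\Psi_fs_0(k)=\pair k{f(k)}$.

Finally, let $T$ be a computable partial injection with domain $C$, and extend $T$ and $T^{-1}$ by $0$ to computable functions $f$ and $g$ on $\N$. Then $T=(\Psi_gs_0)^*\,\Phi\,\Psi_fs_0\,C$ is definable.
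\end{proof}

\section{Proof of Lemma~\ref{lem-finetti}}\label{app-finetti}

We first show that if $U$ and $U'$ are clopen and $U\cap U'\ne\emptyset$, then
\begin{equation}\label{eq-union}
V(U\cup U')=\langle V(U),V(U')\rangle\quad\text{and}\quad G(U\cup U')=\langle G(U),G(U')\rangle.
\end{equation}
A transposition of two disjoint cylinders is a product of transpositions of arbitrarily small cylinders. So the transpositions generate a normal subgroup of $V$, which is all of $V$ by simplicity. It follows that $V(U\cup U')$, which is a copy of $V$, is generated by transpositions of small cylinders, each lying in $U$ or in $U'$. A transposition with one cylinder in each set is a product of three transpositions involving a third small cylinder in $U\cap U'$. This gives the first equality. The second follows, because $G(U\cup U')$ is generated by $V(U\cup U')$ and the $u_\mu$ for any one $\mu$ with $[\mu]\subsetneq U$.

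\begin{proof}[Proof of Lemma~\ref{lem-finetti}]
The argument is the same for $G$ and for $V$. We may assume that $Y=J\setminus I$ is nonempty, since otherwise $E_J\le E_I$. Let $\xi\in\ran E_J$, and note that for $v\in V$ the vector $v\xi$ depends only on $v|_J$.

For each nonempty clopen subset $C$ of $O=X\setminus(I\cup J)$, choose an involution $t_C\in V$ which exchanges $Y$ and $C$ and is the identity elsewhere. Suppose that $C_1\cap C_2=\emptyset=C_3\cap C_4$. Then there is $v\in V$ which is the identity on $I\cap J$ and satisfies $vt_{C_1}=t_{C_3}$ and $vt_{C_2}=t_{C_4}$ on $Y$, and hence on $J$. So the inner product of $t_C\xi$ and $t_{C'}\xi$ has the same value $\kappa$ for all disjoint $C$ and $C'$.

Choose disjoint nonempty clopen sets $O_1,O_2\subset O$, and inside each $O_a$ a sequence of disjoint nonempty clopen sets $C_{a,k}$. Put $\eta_{a,n}=\frac1n\sum_{k=1}^nt_{C_{a,k}}\xi$. Then
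\[
(\eta_{a,m}\mid\eta_{b,n})=\kappa+\delta_{a,b}\,\frac{\|\xi\|^2-\kappa}{\max(m,n)},
\]
so both sequences converge in norm to one vector $\eta$. For $a=1,2$, the vectors $\eta_{a,n}$, and therefore $\eta$, are fixed by the group attached to $X\setminus((I\cap J)\cup O_a)$. These two sets both contain $Y$, and their union is $X\setminus(I\cap J)$. So $\eta\in\ran E_{I\cap J}$ by \eqref{eq-union}.

Each $t_C$ is supported in $X\setminus I$, so $E_I\xi=E_I\eta=\eta$. Thus the range of $E_IE_J$ lies in that of $E_{I\cap J}$, and $E_IE_J=E_{I\cap J}E_IE_J=E_{I\cap J}$.
\end{proof}

\section{Proof of Proposition~\ref{prop-T}}\label{app-T}

We use two published results. Ershov and Jaikin-Zapirain proved that the elementary group $EL_3(\Lambda)$ has property~(T) for every finitely generated unital ring $\Lambda$ \cite[Theorem~1.1]{ej}. Shalom proved that every discrete group with property~(T) is a quotient of a finitely presented group with property~(T) \cite{sha}.

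Let $M_0$ be the vector space over $\mathbb F_2$ with basis $(\delta_n)_{n\in\N}$, and let $\Lambda$ be the ring of endomorphisms of $M_0$ generated by the linear maps induced by $s_0$, $s_1$, $s_0^*$ and $s_1^*$. The group $K=EL_3(\Lambda)$ has property~(T). It is generated by finitely many involutions, namely the elementary matrices whose off-diagonal entry is $1$ or one of these four maps, and these act computably on $M=M_0^3$. The group $V$ is contained in the unit group of $\Lambda$. Since $V$ is perfect, Whitehead's lemma shows that $v\mapsto\operatorname{diag}(v,1,1)$ embeds it in $K$. The set $Y=\{(\delta_n,0,0):n\in\N\}$ is $V$-invariant.

We now use an Eilenberg swindle. Identify $\N\times M$ with $\N$ by a computable bijection which takes $(0,(\delta_n,0,0))$ to $2n$. Let $K$ act by $\kappa(k)(j,m)=(j,km)$, and define
\[
\beta(j,m)=\begin{cases}(j+1,m)&\text{if $m\in Y$,}\\(j,m)&\text{if $m\notin Y$.}\end{cases}
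\]
Then $\beta$ is a bijection of $\N$ onto the odd numbers which commutes with $\kappa(V)$. Define a second action by letting $\kappa'(k)$ be $\beta\kappa(k)\beta^{-1}$ on the odd numbers and the identity on the even numbers. For $v\in V$, the permutation $v_0$ is supported on the even numbers, so it commutes with $\kappa'(K)$, and
\begin{equation}\label{eq-swindle}
\kappa(v)=v_0\,\kappa'(v).
\end{equation}
We take $\Theta_0$ to be the set of images under $\kappa$ and $\kappa'$ of the generating involutions of $K$.

\begin{proof}[Proof of Proposition~\ref{prop-T}]
Let $\widetilde K$ be a finitely presented Kazhdan group which maps onto $K$. Since $V$ is finitely presented, we may assume, after adding finitely many relations to $\widetilde K$, that the embedding $V\to K$ lifts to $\widetilde K$. The operators $\kappa(k)_0$ and $\kappa'(k)_0$ lie in the image of $F$. So finitely many valid relations ensure that $k\mapsto\kappa(k)_0$ and $k\mapsto\kappa'(k)_0$ lift to homomorphisms $\lambda,\lambda':\widetilde K\to G$. Let $\R_0$ consist of these relations together with
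\begin{gather}
\lambda(v)=v_{00}\lambda'(v)\quad\text{and}\quad v_{00}\lambda'(v')=\lambda'(v')v_{00},\label{eq-lambda}\\
\hat u_0=u_{00}\,\hat u_{010}\,\hat u_{011},\label{eq-hatgroup}
\end{gather}
where $v$ and $v'$ run through a finite generating set for $V$ and $u$ runs through $\Sigma_0$. They are valid by \eqref{eq-swindle} and \eqref{eq-hat}. If $\R\supset\R_0$, then \eqref{eq-lambda} holds in $G=G_\R$ for all $v,v'\in V$.

Consider a unitary representation of $G$ with a sequence $(\xi_n)$ of almost invariant unit vectors. Since $\widetilde K$ has property~(T), the sequence is almost invariant uniformly over $\lambda(\widetilde K)$ and over $\lambda'(\widetilde K)$ \cite[Proposition~1.1.9]{bhv}. By \eqref{eq-lambda} it is almost invariant uniformly over $V([00])$, and hence over each conjugate of this group. For the rest of the proof, let $E_I$ denote the projection onto the vectors fixed by $V(X\setminus I)$, and let $P=E_\varnothing$. Since $E_I\xi_n$ lies in the closed convex hull of the orbit of $\xi_n$ under $V(X\setminus I)$, we have $\|E_I\xi_n-\xi_n\|\to0$ for every nonempty clopen $I$. By Lemma~\ref{lem-finetti}, $P=E_{[00]}E_{[01]}$, so $\|P\xi_n-\xi_n\|\to0$ too.

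For $u\in\Sigma$, the self-adjoint contraction $b_u=Pu_\mu P$ on $\ran P$ does not depend on $\mu$. Suppose that $I$ and $J$ are disjoint and do not cover $X$, and that $g$ and $g'$ commute with $V(X\setminus I)$ and $V(X\setminus J)$ respectively. Then Lemma~\ref{lem-finetti} gives
\[
Pgg'P=PgE_IE_Jg'P=PgP\,Pg'P.
\]
So the $b_u$ commute with one another, and \eqref{eq-hatgroup} yields
\[
b_{\hat u}=b_ub_{\hat u}^2\qquad(u\in\Sigma_0).
\]
At each point of the joint spectrum, either $b_{\hat u}=0$ or $b_ub_{\hat u}=1$. Hence $b_{\hat u}$ takes only the values $0$ and $\pm1$, and the positive operator $\sum_{u\in\Sigma_0}(1-b_{\hat u})$ on $\ran P$ has integer spectrum.

The vectors $P\xi_n$ show that $0$ is in this spectrum. Being isolated, it is an eigenvalue. A corresponding unit eigenvector $\xi$ satisfies $b_{\hat u}\xi=\xi$, and then $b_u\xi=b_ub_{\hat u}^2\xi=\xi$, for every $u\in\Sigma_0$. Thus $(u_\mu\xi\mid\xi)=1$ for all $u\in\Sigma$ and all $\mu$, so $\xi$ is fixed by every $u_\mu$ as well as by $V$. It is therefore $G$-invariant, and $G$ has property~(T).
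\end{proof}

\end{document}
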